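\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ma}{\mathcal}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Explicit Reed-Solomon codes attaining the generalized Singleton bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Shangguan and Tamo conjectured that over large fields most Reed-Solomon (RS) codes of rate $R$ are list-decodable from the optimal radius $\frac{L}{L+1}(1-R)$ with list size $L$. Brakensiek, Gopi and Makam proved the conjecture, but no polynomial time construction of such codes has been found. The best construction takes quasipolynomial time for $L=2$, and needs a doubly exponential field for $L\ge 3$.

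In this paper we give a deterministic polynomial time construction for every fixed $L$. The codes attain the generalized Singleton bound exactly, also in the average-radius sense, and they are higher order MDS. For length $n$ and dimension $k$ the field has size $n^{O_L(k^6)}$, and size $n^{O(k^3)}$ when $L=2$. An exponential field size is known to be necessary. The evaluation points are small perturbations of truncated solutions of one differential equation. The proof uses a Wronskian attached to this equation, and the Schlesinger equations of an interpolation problem.
\end{abstract}

\section{Introduction}
\noindent This paper is concerned with writing down Reed-Solomon (RS) codes whose decoding radius is the \emph{largest possible} for a given list size. We show that for every fixed list size this can be done in polynomial time.

A code of length $n$ is $(r,L)$ list-decodable if no Hamming ball of radius $rn$ contains more than $L$ of its codewords. Shangguan and Tamo \cite{ST} proved the \emph{generalized Singleton bound}: up to rounding, a linear code of rate $R$ over a field with more than $L$ elements can be $(r,L)$ list-decodable only if
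\begin{equation}\label{singleton}
r\le \frac{L}{L+1}(1-R).
\end{equation}
They showed that for $L=2,3$ most RS codes over large fields attain \eqref{singleton}, and conjectured the same for every $L$. Brakensiek, Gopi and Makam \cite{BGM} deduced the conjecture from the GM-MDS theorem \cite{Lovett,YH}. Exact optimality at constant rate forces the field size to be exponential in $n$ \cite{BDG,AGL2}. A symbol of such a field still has only polynomially many bits, so this does not rule out an efficient construction.

If one allows a fixed gap $\epsilon>0$ in \eqref{singleton}, the problem is by now well understood. Random evaluation points work over fields of quadratic \cite{GZ} and even linear \cite{AGL1} size. Explicit evaluation points were recently found by Alrabiah, Goyal and Guruswami \cite{AGG} over fields of size $n^{O_\epsilon(1)}$, and by Yuan and Zhu \cite{YZ} over prime fields of linear size. Moreover, RS codes over prime fields can be efficiently decoded up to capacity \cite{BCPZZ,Jeronimo}.

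Much less is known about explicit codes with no gap. For $L=2$, the construction of \cite{ST} uses a field of size $2^{k^n}$, where $k$ is the dimension. Roth \cite{Roth} reduced this to $n^{k^{O(k)}}$. Very recently Chatterjee, Ghosh, Guo, Gurjar, Raj and Zhang \cite{CGG} reduced it to $n^{n^{O(\log n)}}$, with a quasipolynomial construction time. For $L\ge3$, the best construction we are aware of is that of Brakensiek, Dhar and Gopi \cite{BDG}, whose field size at constant rate is $n^{(Ln)^{O(Ln)}}$. A single symbol of that field has exponentially many bits.

\vspace{3mm}
{\bf Our contribution.} We obtain the following results.
\begin{itemize}
\item {\bf Optimal codes for every list size.} For every fixed $L$ we construct RS codes attaining \eqref{singleton} over a field of size $n^{O_L(k^6)}$. The construction takes polynomial time, and the exponent of the polynomial does not depend on $L$.
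\item {\bf Higher order MDS codes.} The same codes are MDS$(L+1)$. In fact, they behave like generic RS codes with respect to every system of agreement constraints on $L+1$ codewords.
\item {\bf A simpler construction.} A one-line formula gives optimal codes for $L=2$ over a field of size $n^{O(k^3)}$. It also gives, in polynomial time, a single code that is within $L/2$ errors of \eqref{singleton} for all $L\le n$ simultaneously.
\end{itemize}
We do not reach the field size $n^{O_L(k)}$ of the existence proofs, and our fields have characteristic larger than $n$.

\subsection{Definitions and Results}
\noindent Let $n>k\ge1$ and $R=k/n$. An \emph{evaluation vector} over a field $\F$ is a vector $\vec\alpha\in\F^n$ with distinct entries. The $[n,k]$-RS code that it defines consists of the words $(f(\alpha_1),\ldots,f(\alpha_n))$ with $f\in\F[x]$ and $\deg f<k$. We write $d_H$ for the Hamming distance, and use the following average-radius form of optimality, which is called LD-MDS$(\le L)$ in \cite{BGM} and goes back to \cite{Roth}.

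\begin{definition}
An $[n,k]$-code is \emph{strongly optimal $L$ list-decodable} if for every $1\le\ell\le L$, every word $\vec y$ and all distinct codewords $\vec c_0,\ldots,\vec c_\ell$,
$$\sum_{j=0}^{\ell}d_H(\vec c_j,\vec y)>\ell(n-k).$$
\end{definition}

Such a code is $(\frac{\ell}{\ell+1}(1-R),\ell)$ list-decodable for every $\ell\le L$. A code is MDS$(\ell)$ \cite{BGM0} if, for all $S_1,\ldots,S_\ell\subseteq[n]$, the spans of the corresponding $\ell$ sets of columns of its generator matrix intersect in the same dimension as they do for a generic $k\times n$ matrix. The existence result that we make explicit is the following.

\begin{theorem}[Brakensiek, Gopi and Makam \cite{BGM}]\label{generic}
For every prime $p$, the $[n,k]$-RS code over $\F_p(x_1,\ldots,x_n)$ defined by the vector of variables $\vec x=(x_1,\ldots,x_n)$ is strongly optimal $L$ list-decodable and MDS$(L+1)$, for every $L\ge 1$.
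\end{theorem}

\subsection{Explicit optimal list-decodable RS codes}
\noindent Both of our constructions are based on the polynomial
$$\phi_N(u)=\sum_{j=1}^{N}\frac{j^{j-1}}{j!}u^j\in\F_p[u],\qquad 1\le N<p.$$

\smallskip
\noindent{\bf Optimal 2 list-decodable RS codes:} In the first construction the evaluation points are the values of $\phi_N$ on an arithmetic progression.

\begin{theorem}\label{simple}
Let $L\ge2$ and $N=L(k-1)+\binom L2$. Let $p>\max\{n,N\}$ be a prime, and let $\gamma$ have degree at least $NLk^2$ over $\F_p$. Then the vector
$$(\phi_N(\gamma),\phi_N(2\gamma),\ldots,\phi_N(n\gamma))$$
defines an $[n,k]$-RS code over $\F_p(\gamma)$ in which, for every $1\le \ell\le L$, every word $\vec y$ and all distinct codewords $\vec c_0,\ldots,\vec c_\ell$,
\begin{equation}\label{near}
\sum_{j=0}^{\ell}d_H(\vec c_j,\vec y)\ge \ell(n-k+1)-\binom{\ell}{2}.
\end{equation}
In particular, the code is strongly optimal $2$ list-decodable.
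\end{theorem}

For $L=2$ one can take $p<4n$ and $\gamma$ of degree $4k^3$. For $L=n$ the degree is still polynomial in $n$, and by \eqref{near} the code is $(\frac{\ell}{\ell+1}(1-R-\frac{\ell-2}{2n}),\ell)$ list-decodable for all $2\le\ell\le n$. Hence it is $(1-R-\epsilon,\lceil2/\epsilon\rceil)$ list-decodable for all $\sqrt{2/n}\le\epsilon<1-R$ at once.

\smallskip
\noindent{\bf Optimal $L$ list-decodable RS codes:} For $\ell\ge3$, \eqref{near} misses strong optimality by a constant depending on $\ell$. We remove this loss by a perturbation. Set
\begin{equation}\label{parameters}
\lambda=2^{11L},\qquad N=\lambda k,\qquad E=\lambda^{\lambda^3+11}k^4,
\end{equation}
and let $p>\max\{n,\lambda^3k\}$ be a prime. For $i\in[n]$ define $\alpha_i(t)\in\F_p[t]$ by
\begin{equation}\label{points}
\alpha_i(t)=\phi_N(it)+t^E\left(\sum_{b=1}^{\lambda^3}\frac{t^{\lambda^{10+b}k^4}}{t^{\lambda^6k^3}+b-\phi_N(it)}\ \bmod t^E\right),
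\end{equation}
where the sum is expanded as a power series in $t$ and truncated. Our main result is as follows.

\begin{theorem}[Explicit construction]\label{main}
Let $L\ge2$, and let $\gamma$ have degree at least $\lambda^{\lambda^3+12}k^6$ over $\F_p$. Then $(\alpha_1(\gamma),\ldots,\alpha_n(\gamma))$ defines an $[n,k]$-RS code over $\F_p(\gamma)$ which is strongly optimal $L$ list-decodable and MDS$(L+1)$.
\end{theorem}

An irreducible polynomial of degree $e$ over $\F_p$ can be found deterministically in time polynomial in $p$ and $e$ \cite{Shoup}. With the smallest allowed $p$ and $e$, the field in Theorem \ref{main} therefore has size at most $n^{c(L)k^6}$, and the code is constructed in time $c(L)n^{O(1)}$, where $c(L)=2^{2^{O(L)}}$. For comparison, every strongly optimal $2$ list-decodable code needs a field of size at least $\binom{n-2}{k-1}-1$ \cite{BDG}.

\subsection{Outline of the paper}
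\noindent Section \ref{ideas} describes the main ideas and fixes the notation. Section \ref{patterns} reduces list-decodability to the ranks of certain matrices. Theorem \ref{simple} is proved in Section \ref{two}. Section \ref{modules} develops the tools needed for larger lists, and Theorem \ref{main} is proved in Section \ref{all}. Section \ref{conclusion} lists some open questions.

\section{An overview of the key ideas and notations}\label{ideas}
\noindent As in \cite{ST}, the task is to find a common non-root of a family of nonzero determinants $\Delta(x_1,\ldots,x_n)$. We work over $K=\F_p(t)$, and substitute $t=\gamma$ only at the end. The starting point is the vector $\vec\beta$ with entries $\beta_i=\phi_N(it)$, and the proof has four steps.

\begin{itemize}
\item[(i)] Up to a high power of $t$, all the $\beta_i$ solve the same differential equation. Consequently, there is a derivation of $K[x]$ which nearly preserves the property of vanishing at $\beta_i$, for every $i$, and raises degrees by only one. Its Wronskian bounds the total number of zeros of a space of polynomials. This already gives Theorem \ref{simple}.
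\item[(ii)] It may happen that $\Delta(\vec\beta)=0$. We show that $\Delta$ becomes nonzero once at most $L^4$ suitable entries of $\vec\beta$ are replaced by variables.
\item[(iii)] Combining (i) and (ii), we bound the multiplicity of $\Delta$ at $\vec\beta$ in terms of $L$ alone.
\item[(iv)] We find a space of directions, of bounded dimension and independent of $\Delta$, on which the lowest Taylor term of $\Delta$ at $\vec\beta$ does not vanish. Formula \eqref{points} moves $\vec\beta$ in these directions.
\end{itemize}

Several ingredients come from earlier work. Counting zeros with a Wronskian is the method of Guruswami and Kopparty \cite{GK} for subspace designs, and the passage from such a count to list-decoding is due to Chen and Zhang \cite{CZ}. RS codes were viewed as subspace designs over a subfield in \cite{AGG}, using Galois automorphisms. The module of Section \ref{modules}, its degrees and its minors are also used in \cite{YZ}. The equation in (i) is of Loewner type, the identities behind (ii) and (iv) are Schlesinger's isomonodromy equations \cite{Schlesinger}, and the directions in (iv) are algebraic versions of Schiffer variations. Looking for a monomial of small support after a shift is a familiar strategy in identity testing \cite{ASS}.

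\subsection{Notations}
\noindent Throughout, $p>n$ is a prime and all fields have characteristic $p$. We write $[n]=\{1,\ldots,n\}$,
$$K=\F_p(t),\qquad K'=\F_p(t^p),\qquad \beta_i=\phi_N(it),$$
where $N<p$ is specified in each section. Since $\beta_i\equiv it \pmod{t^2}$, the $\beta_i$ are distinct. We denote by $\F^{<k}[x]$ the space of polynomials of degree less than $k$, and by $\partial_x$ and $\partial_i$ the derivatives with respect to $x$ and $x_i$.

The degree of a rational function is the degree of its numerator minus that of its denominator. The degree of a vector or a matrix is the largest degree of an entry. The \emph{order} of a function at a point is the lowest total degree occurring in its Taylor expansion there. For a matrix $Y$, we write $\wedge^cY$ for its $c$-th exterior power, i.e., the matrix of its $c\times c$ minors.

For a finite-dimensional $K'$-subspace $W\subseteq K[x]$, define
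$$W_{i,s}=\{h\in W:(x-\beta_i)^s\mid h\},\qquad \nu_i(W)=\sum_{s\ge1}\dim_{K'}W_{i,s}.$$
We will need the following classical fact, which holds in every characteristic.

\begin{fact}[Wronskian criterion, see, e.g., \cite{Kaplansky}]\label{criterion}
Let $D$ be a derivation of a field. Elements $h_1,\ldots,h_r$ of the field satisfy $\det(D^{s-1}h_j)_{s,j\in[r]}\ne0$ if and only if they are linearly independent over the subfield $\ker D$.
\end{fact}

\section{Pattern matrices}\label{patterns}
\noindent The next definition is a variant of the intersection matrices of \cite{ST} in which arbitrary linear constraints over $\F_p$ are allowed.

\begin{definition}[Pattern matrix]
A \emph{pattern of width $m$} is a tuple $\ma B=(B_1,\ldots,B_n)$, where $B_i$ is a $c_i\times m$ matrix over $\F_p$ and $c_i\ge0$. Its \emph{pattern matrix} $M_{\ma B}(\vec x)$ is the $(\sum_i c_i)\times mk$ matrix, in the monomial basis, of the map
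$$f\longmapsto(B_1f(x_1),\ldots,B_nf(x_n)),$$
where $f$ is a column of $m$ polynomials of degree less than $k$. The pattern is \emph{nonsingular} if $\sum_ic_i=mk$ and $\det M_{\ma B}(\vec x)$ is a nonzero polynomial.
\end{definition}

Two evaluation vectors $\vec\alpha$ and $\vec\alpha'$, possibly over different fields, are called \emph{$L$-equivalent} if $\rank M_{\ma B}(\vec\alpha)=\rank M_{\ma B}(\vec\alpha')$ for every pattern $\ma B$ of width at most $L$.

\begin{lemma}\label{transfer}
Let $\ma C$ and $\ma C'$ be the $[n,k]$-RS codes defined by $L$-equivalent vectors $\vec\alpha$ and $\vec\alpha'$, where the field of $\ma C'$ is infinite.
\begin{enumerate}
\item Let $1\le\ell\le L$. For every word $\vec y$ and distinct $\vec c_0,\ldots,\vec c_\ell\in\ma C$, there are a word $\vec y\,'$ and distinct $\vec c_0{}',\ldots,\vec c_\ell{}'\in\ma C'$ with $d_H(\vec c_j{}',\vec y\,')\le d_H(\vec c_j,\vec y)$ for all $j$.
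\item If $\ma C'$ is MDS$(L+1)$, then so is $\ma C$.
\end{enumerate}
\end{lemma}

\begin{proof}
By translating, assume that $\vec c_0=0$. Let $T_i$ be the set of $j$ for which $\vec c_j$ agrees with $\vec y$ in coordinate $i$. Consider unknown polynomials $g_1,\ldots,g_\ell$ of degree less than $k$, and put $g_0=0$. The equations $g_j(x_i)=g_{j'}(x_i)$, for $i\in[n]$ and $j,j'\in T_i$, form a pattern of width $\ell$. For $a\ne b$, the solutions with $g_a=g_b$ are the solutions of a pattern of width $\ell-1$, obtained by eliminating one unknown. At $\vec\alpha$ they form a proper subspace of the space of all solutions, because the $\vec c_j$ are distinct. By $L$-equivalence the same holds at $\vec\alpha'$. A vector space over an infinite field is not a finite union of proper subspaces, so at $\vec\alpha'$ there is a solution with $g_0,\ldots,g_\ell$ distinct. Take the corresponding codewords, and let $y'_i$ be the common value of $g_j(\alpha_i')$, $j\in T_i$ (or $0$, if $T_i$ is empty).

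For the second part, let $V_j$ be the space of polynomials of degree less than $k$ that vanish at the points indexed by $S_j$. Its dimension is $\max\{k-|S_j|,0\}$. The intersection of the $L+1$ column spans is the annihilator of $\sum_jV_j$, so its dimension is
$$k-\sum_j\dim V_j+\dim\Big\{(g_j)\in\prod_jV_j:\sum_jg_j=0\Big\}.$$
After eliminating $g_{L+1}$, the last space is the kernel of a pattern matrix of width $L$. Hence the dimension is the same for both codes.
\end{proof}

\section{Optimal 2 list-decodable RS codes}\label{two}
\noindent In this section we carry out step (i) and prove Theorem \ref{simple}.

\subsection{The zeros of a space of polynomials}
\noindent Let $1\le N<p$. The tree function $T(u)=\sum_{j\ge1}j^{j-1}u^j/j!$ satisfies $T=ue^T$ over $\mathbb Q$, and therefore $(1-T)uT'=T$. Truncating and reducing modulo $p$ gives $(1-\beta_i)t\beta_i'\equiv\beta_i\pmod{t^{N+1}}$, where $\beta_i'=d\beta_i/dt$. Hence the $K'$-linear derivation
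$$D=(1-x)\,t\frac{\partial}{\partial t}+x\frac{\partial}{\partial x}$$
of $K(x)$ satisfies
\begin{equation}\label{invariant}
D(x-\beta_i)=x-(1-x)t\beta_i'\equiv(1+t\beta_i')(x-\beta_i)\pmod{t^{N+1}}.
\end{equation}
It raises the degree in $x$ of a polynomial by at most one.

\begin{lemma}\label{constants}
The kernel of $D$ is $K'(x^p)$.
\end{lemma}

\begin{proof}
Write $g\in K(x)$ uniquely as $\sum_{a=0}^{p-1}t^ag_a$ with $g_a\in K'(x)$. Then $Dg=0$ if and only if $x\,\partial_xg_a=a(x-1)g_a$ for every $a$. If $a\ne0$ and $g_a\ne0$, the right side has larger degree than the left side. Thus $Dg=0$ if and only if $g=g_0$ and $\partial_xg_0=0$.
\end{proof}

The next lemma is the only special property of $\vec\beta$ that we use.

\begin{lemma}\label{zeros}
Let $W\subseteq K[x]$ be a $K'$-subspace of dimension $r\ge1$ whose members have degree at most $d$. If $rd+\binom r2\le N$, then
$$\sum_{i=1}^n\nu_i(W)\le rd+\binom r2.$$
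\end{lemma}

\begin{proof}
Let $\ma O\subseteq K$ be the ring of functions with no pole at $t=0$. For $0\ne h\in K[x]$, let $v(h)$ be the least $t$-adic valuation of a coefficient of $h$, and let $\bar h\in\F_p[x]$ be the value of $t^{-v(h)}h$ at $t=0$. Call $(v(h)\bmod p,\deg\bar h)$ the \emph{index} of $h$. A basis $h_1,\ldots,h_r$ of $W$ is \emph{reduced} if its indices are distinct and $0\le v(h_j)<p$ for all $j$.

Any ordered basis can be made reduced without changing the spans of its initial segments. Indeed, expand polynomials in the $K'$-basis $\{t^ax^s:0\le a<p,\ s\ge0\}$. Valuations of elements of $K'$ are multiples of $p$, so a polynomial of index $(a,s)$ has a nonzero coordinate at $t^ax^s$. For $j=2,\ldots,r$ in turn, subtract from $h_j$ a combination of $h_1,\ldots,h_{j-1}$ that clears its coordinates at their indices. This is a triangular system, and the resulting $h_j$ has a new index. Finally, scale by powers of $t^p$.

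For a reduced basis, put $v_j=v(h_j)$ and
$$\Psi=t^{-(v_1+\cdots+v_r)}\det(D^{s-1}h_j)_{s,j\in[r]}.$$
Since $D$ preserves $t^v\ma O[x]$ for every $v$, we have $\Psi\in\ma O[x]$. Also $\deg_x\Psi\le rd+\binom r2$. Replacing every $h_j$ by $t^{v_j}\bar h_j$ does not change $\Psi$ modulo $t$, and turns it into an element of $\F_p[x]$. The polynomials $t^{v_j}\bar h_j$ have distinct indices, and they have degree less than $p$ in both $t$ and $x$. They are therefore linearly independent over $K'(x^p)$. By Lemma \ref{constants} and Fact \ref{criterion},
\begin{equation}\label{primitive}
\Psi\not\equiv0\pmod t.
\end{equation}
Passing to another reduced basis multiplies $\Psi$ by an element of $K$, which by \eqref{primitive} is a unit of $\ma O$.

Fix $i$, and choose a reduced basis such that every $W_{i,s}$ is spanned by an initial segment. The orders $e_j$ of the $h_j$ at $\beta_i$ then add up to $\nu_i(W)$. Let $\ma I_e$ be the ideal of $\ma O[x]$ generated by $(x-\beta_i)^e$ and $t^{N+1}$. By \eqref{invariant}, $D$ preserves $t^{v}\ma I_e$. As $h_j\in t^{v_j}\ma I_{e_j}$, expanding the determinant gives $\Psi\in\ma I_{\nu_i(W)}$.

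Now substitute $x=tz$. In the ring $(\ma O/t^{N+1})[z]$, the polynomial $\Psi(tz)$ is divisible by $(z-\beta_i/t)^{\nu_i(W)}$ for every $i$. Since $\beta_i/t\equiv i\pmod t$, these monic polynomials generate pairwise comaximal ideals, so their product divides $\Psi(tz)$. If $\sum_i\nu_i(W)>\deg_x\Psi$, it follows that $\Psi(tz)\equiv0\pmod{t^{N+1}}$. As $\deg_x\Psi\le N$, every coefficient of $\Psi$ is then divisible by $t$, contradicting \eqref{primitive}.
\end{proof}

\subsection{Proof of Theorem \ref{simple}}
\noindent We combine Lemma \ref{zeros} with the partition argument of \cite{CZ}.

\begin{proof}[\textbf{Proof of Theorem \ref{simple}}]
The differences $\beta_i-\beta_j$, and the minors of $M_{\ma B}(\vec\beta)$ for patterns of width at most $L$, are polynomials in $\F_p[t]$ of degree less than $NLk^2$. Those that are nonzero do not vanish at $\gamma$. Hence the vector in the theorem is an evaluation vector that is $L$-equivalent to $\vec\beta$. By Lemma \ref{transfer}, it suffices to prove \eqref{near} for the code over $K$ defined by $\vec\beta$.

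Let $f_0,\ldots,f_\ell\in K^{<k}[x]$ be distinct, and let $T_i=\{j:f_j(\beta_i)=y_i\}$. Write $a_+=\max\{a,0\}$ and $g(\ell)=\ell(k-1)+\binom\ell2$. We show by induction on $\ell\le L$ that
\begin{equation}\label{weight}
\sum_{i=1}^n(|T_i|-1)_+\le g(\ell).
\end{equation}
The case $\ell=0$ is trivial. For $\ell\ge1$, let $W$ be the $K'$-span of the $f_j-f_0$, and relabel so that $f_1-f_0,\ldots,f_r-f_0$ is a basis of $W$. For $0\le a\le r$, let $P_a$ consist of those $j$ for which $a$ is the least integer such that $f_j-f_0$ lies in the span of the first $a$ basis vectors. These $r+1\ge 2$ sets are nonempty and partition $\{0,\ldots,\ell\}$.

Suppose that $T_i$ meets $s\ge1$ of the parts. Pick one member of $T_i$ from each of them, and subtract the polynomial in the lowest part from the others. This gives $s-1$ linearly independent members of $W_{i,1}$. Therefore
$$(|T_i|-1)_+\le\nu_i(W)+\sum_{a=0}^r(|T_i\cap P_a|-1)_+.$$
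By Lemma \ref{zeros} and the induction hypothesis, the sum over $i$ is at most $g(r)+\sum_ag(|P_a|-1)$. Since $g$ is superadditive and $r+\sum_a(|P_a|-1)=\ell$, this proves \eqref{weight}. The sum of the distances is thus $(\ell+1)n-\sum_i|T_i|\ge\ell n-g(\ell)$, which is \eqref{near}.
\end{proof}

\section{Interpolation modules, fundamental matrices and their applications}\label{modules}
\noindent From now on the parameters are those of \eqref{parameters}, and $p>\max\{n,\lambda^3k\}$. Fix a nonsingular pattern $\ma B$ of width $1\le m\le L$, and put
$$\Delta=\det M_{\ma B}(\vec x),\qquad I=\{i:c_i>0\},\qquad\sigma=m^2.$$
Each $B_i$ has independent rows, so $c_i\le m$. Also $|I|\le mk$, the total degree of $\Delta$ is less than $mk^2$, and its degree in each variable is less than $mk<p$. Only the variables $x_i$ with $i\in I$ occur, and in the analysis of $\Delta$ the index $i$ ranges over $I$.

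\subsection{The module of a pattern}
\noindent Consider the $K[x]$-module
$$\ma M=\{f\in K[x]^m:B_if(\beta_i)=0\text{ for all }i\}.$$
By interpolation, it has codimension $mk$ in $K[x]^m$. Order the monomials $x^s\vec e_a$ first by $s$ and then by $a$, where $\vec e_1,\ldots,\vec e_m$ is the standard basis. Let $d_a$ be the least $s$ for which $x^s\vec e_a$ is the leading monomial of a member of $\ma M$. The monomials $x^s\vec e_a$ with $s<d_a$ are called \emph{standard}. They are exactly the monomials that are not leading monomials of $\ma M$, so they form a basis of $K[x]^m/\ma M$. In particular, $\sum_ad_a=mk$.

\begin{lemma}\label{degrees}
For all $a,b\in[m]$ we have $d_a\ge k-m$ and $d_a-d_b\le\sigma$.
\end{lemma}

\begin{proof}
Let $0\ne f\in\ma M$ have degree $d<k$. Let $W$ be the $K'$-span of its entries, and let $r=\dim W\le m$. Write $f=Sh$, where the entries of $h$ form a basis of $W$ and $S$ is an $m\times r$ matrix of rank $r$ over $K'$. The entries of $B_iSh$ vanish at $\beta_i$, so $\rank(B_iS)\le\nu_i(W)$.

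If $\sum_i\rank(B_iS)<rk$, then the equations $B_iSg(x_i)=0$ have a nonzero solution $g$ of degree less than $k$ over $K'(\vec x)$. Then $Sg$ is a nonzero vector in the kernel of $M_{\ma B}(\vec x)$, which is impossible. Hence, by Lemma \ref{zeros},
$$rk\le\sum_i\nu_i(W)\le rd+\binom r2,$$
and $d\ge k-m$. Each $d_a$ is the degree of a nonzero member of $\ma M$, so the first inequality follows. For the second, the numbers $d_a-(k-m)$ are nonnegative and add up to $m^2$.
\end{proof}

\subsection{The fundamental matrix}
\noindent We now let the points move. Let $\ma R\subseteq K(\vec x)$ be the ring of rational functions that are defined at $\vec\beta$. Let $\Delta^*$ be the determinant of the map $f\mapsto(B_if(x_i))_i$ on the span of the standard monomials. Then $\Delta^*(\vec\beta)\ne0$, so $\Delta^*$ is a unit of $\ma R$. We can therefore subtract from each $x^{d_b}\vec e_b$ an $\ma R$-combination of standard monomials so that it satisfies all the constraints. The resulting columns form the \emph{fundamental matrix} $Y\in\ma R[x]^{m\times m}$. It satisfies $B_iY(x_i)=0$ for all $i$, and
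\begin{equation}\label{infinity}
Y=\diag(x^{d_1},\ldots,x^{d_m})\,H,\qquad H=\sum_{s\ge0}G_sx^{-s},
\end{equation}
where $G_s\in\ma R^{m\times m}$ and $G_0$ is the identity matrix.

Choose an invertible matrix $U_i$ over $\F_p$ whose first $c_i$ rows are those of $B_i$. Then
\begin{equation}\label{local}
U_iY=Z_iY_i,\qquad Z_i=\diag(\underbrace{x-x_i,\ldots,x-x_i}_{c_i},1,\ldots,1),\qquad Y_i\in\ma R[x]^{m\times m}.
\end{equation}
By \eqref{infinity}, $\det Y$ is monic of degree $mk$, so \eqref{local} gives $\det Y=\prod_i(x-x_i)^{c_i}$. In particular $Y_i$ is invertible at $x=x_i$. These statements remain true after substituting $\vec x=\vec\beta$.

\begin{lemma}[Schlesinger equations]\label{schlesinger}
There are matrices $A_i\in\ma R^{m\times m}$ such that, with $A(x)=\sum_iA_i/(x-x_i)$,
\begin{align}
\partial_iY&=-\frac{YA_i}{x-x_i},\qquad\partial_xY=YA(x),\label{dY}\\
\partial_iG_s&=-\sum_{j=1}^{s}G_{s-j}A_ix_i^{j-1},\label{dG}\\
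\partial_iA(x)&=\frac{A_i}{(x-x_i)^2}+\frac{A_iA(x)-A(x)A_i}{x-x_i}.\label{dA}
\end{align}
\end{lemma}

\begin{proof}
Let $\partial$ be $\partial_x$ or one of the $\partial_i$. As a function of $x$, the matrix $Y^{-1}\partial Y$ has poles only at the points $x_j$, and by \eqref{infinity} it has negative degree. By \eqref{local},
$$Y^{-1}\partial Y=Y_j^{-1}(Z_j^{-1}\partial Z_j)Y_j+Y_j^{-1}\partial Y_j,$$
and the last term has no pole at $x_j$. For $\partial=\partial_x$ the first term has a simple pole at $x_j$. Let $A_j$ be its residue. Since $\partial_jZ_j=-\partial_xZ_j$, and $\partial_iZ_j=0$ for $i\ne j$, partial fractions give \eqref{dY}.

It follows that $\partial_iH=-HA_i/(x-x_i)$, and expanding in $1/x$ gives \eqref{dG}. In particular $A_i=-\partial_iG_1$ has entries in $\ma R$. Finally, \eqref{dA} is obtained by substituting \eqref{dY} into $\partial_i\partial_xY=\partial_x\partial_iY$.
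\end{proof}

The next lemma shows that, up to a unit, $\Delta$ depends on $\vec x$ through only $m^4$ functions.

\begin{lemma}\label{few-functions}
The function $F=\Delta/\Delta^*$ is a polynomial over $\F_p$ in the entries of $G_1,\ldots,G_\sigma$.
\end{lemma}

\begin{proof}
For a Laurent series in $1/x$, let $[\cdot]_+$ be its polynomial part and $[\cdot]_-$ the rest. For $f\in\ma R[x]^m$, consider
$$f-Y[Y^{-1}f]_+=Y[Y^{-1}f]_-.$$
The left side is a polynomial vector with the same values $B_if(x_i)$ as $f$. By \eqref{infinity}, the right side shows that it is a combination of standard monomials. Hence $F$ is the determinant of this linear map, from the vectors of degree less than $k$ to the span of the standard monomials.

The map fixes every standard monomial. So, up to sign, $F$ is the minor with columns $x^s\vec e_b$, $d_b\le s<k$, and rows $x^{s'}\vec e_a$, $k\le s'<d_a$. The corresponding entry is the coefficient of $x^{s'-d_a}$ in the $a$-th entry of $H[x^{s-d_b}H^{-1}\vec e_b]_-$. It is a polynomial in the entries of those $G_j$ with $j\le(s-d_b)+(d_a-s')$. This bound is less than $d_a-d_b\le\sigma$, by Lemma \ref{degrees}.
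\end{proof}

\subsection{Few variables suffice}
\noindent For $J\subseteq I$ and $g\in\ma R$, let $g|_J$ be obtained by substituting $x_i=\beta_i$ for all $i\notin J$. It belongs to the field $K(x_J)=K(x_j:j\in J)$. The following proposition is step (ii).

\begin{proposition}\label{support}
There is a set $J\subseteq I$ with $|J|\le m^4$ and $\Delta|_J\ne0$.
\end{proposition}

\begin{proof}
Let $\vec w_i=(A_i,x_iA_i,\ldots,x_i^{\sigma-1}A_i)\in\ma R^{m^4}$. Choose an inclusion-maximal set $J$ for which the vectors $\vec w_j|_J$, $j\in J$, are linearly independent over $K(x_J)$. Then $|J|\le m^4$. For $i\notin J$ put
$$\Omega_i=\vec w_i\wedge\bigwedge_{j\in J}\vec w_j.$$
By maximality $\Omega_i|_{J\cup\{i\}}=0$, and hence $\Omega_i|_J=0$.

We expand in the remaining variables. The substitution $x_i=\beta_i+\epsilon_i$, $i\notin J$, maps $\ma R$ to the local ring
$$\ma S=K(x_J)[\epsilon_i:i\notin J]/(\epsilon_i^p:i\notin J).$$
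Let $\ma S'\supseteq\ma S$ be defined in the same way over the field $K(x_J,x)$. In both rings, let $\mm$ be the nilpotent ideal generated by the $\epsilon_i$. All our derivatives are well defined on these rings and commute with the substitution. The derivatives $\partial_x$ and $\partial_j$, $j\in J$, preserve every power of $\mm$. Moreover, since all exponents of the $\epsilon_i$ are less than $p$, for $r\ge1$ we have
\begin{equation}\label{climb}
g\in\mm^r\ \text{ and }\ \partial_ig\in\mm^r\text{ for all }i\notin J\quad\Longrightarrow\quad g\in\mm^{r+1}.
\end{equation}
Some maximal minor of $(\vec w_j)_{j\in J}$ is a unit of $\ma S$. By Cramer's rule, if $\Omega_i\equiv0\pmod{\mm^r}$, then $\vec w_i$ is congruent modulo $\mm^r$ to an $\ma S$-combination of the $\vec w_j$, $j\in J$.

\begin{claim}\label{rigid}
For every $i\notin J$, we have $\Omega_i=0$ over $\ma S$.
\end{claim}

We first finish the proof using the claim. It gives $\vec w_i=\sum_{j\in J}a_{ij}\vec w_j$ with $a_{ij}\in\ma S$. By Lemma \ref{few-functions}, \eqref{dG} and the chain rule, $\partial_iF$ is the value at $\vec w_i$ of a linear form over $\ma R$ that does not depend on $i$. Hence $\partial_iF=\sum_{j\in J}a_{ij}\partial_jF$ in $\ma S$. By \eqref{climb}, $F\in\mm^r$ therefore implies $F\in\mm^{r+1}$ for every $r\ge1$. If $\Delta|_J=0$, then $F\in\mm$, so $F$ and $\Delta$ are zero in $\ma S$. This is impossible, since $\Delta$ is a nonzero polynomial of degree less than $p$ in each variable.
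\end{proof}

\begin{proof}[Proof of Claim \ref{rigid}]
We show by induction on $r$ that all the $\Omega_i$ vanish modulo $\mm^r$. The case $r=1$ was noted above. Assume the statement for $r$.

Let $y$ be a new variable, and let $\Phi\in(\ma S')^{m^4}$ be the vector of coefficients of $Y(x+y)$ modulo $y^\sigma$. By \eqref{dY}, for every $i\in I$ the vector $\partial_i\Phi$ lists the coefficients of
$$-\frac{Y(x+y)A_i}{x+y-x_i}\equiv-\frac{Y(x+y)}{(x-x_i)^{\sigma}}\sum_{s=0}^{\sigma-1}(-y)^s(x-x_i)^{\sigma-1-s}A_i\pmod{y^\sigma}.$$
The tuple $((x-x_i)^sA_i)_{0\le s<\sigma}$ is obtained from $\vec w_i$ by a triangular linear map with diagonal entries $\pm1$, which does not depend on $i$. Multiplication by $Y(x+y)$ is invertible modulo $y^\sigma$, because $\det Y$ is a unit of $\ma S'$. Thus there is an invertible matrix $T$ over $\ma S'$ such that
\begin{equation}\label{jet}
\partial_i\Phi=(x-x_i)^{-\sigma}\,T\vec w_i\qquad\text{for all }i\in I.
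\end{equation}
By \eqref{dY} we also have $\partial_x\Phi=-\sum_{i\in I}\partial_i\Phi$. Therefore
\begin{equation}\label{omega}
\Omega:=\partial_x\Phi\wedge\bigwedge_{j\in J}\partial_j\Phi=-\prod_{j\in J}(x-x_j)^{-\sigma}\cdot(\wedge^{|J|+1}T)\sum_{i\notin J}\frac{\Omega_i}{(x-x_i)^\sigma}.
\end{equation}
In particular $\Omega\equiv0\pmod{\mm^r}$.

Fix $i\notin J$. By the induction hypothesis and \eqref{jet}, $\partial_i\Phi\equiv\sum_{j\in J}b_j\partial_j\Phi\pmod{\mm^r}$ for some $b_j\in\ma S'$. This congruence may be differentiated with respect to $x$ and to the $x_j$, $j\in J$. Apply $\partial_i$ to the definition of $\Omega$ by the product rule, and substitute the differentiated congruences. Terms with a repeated factor $\partial_j\Phi$ vanish, and what remains is
$$\partial_i\Omega\equiv\sum_{j\in J}\big((\partial_jb_j)\,\Omega+b_j\,\partial_j\Omega\big)\equiv0\pmod{\mm^r}.$$
By \eqref{climb}, $\Omega\equiv0\pmod{\mm^{r+1}}$. Since the $\Omega_i$ vanish modulo $\mm^r$, \eqref{omega} now gives
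$$\sum_{i\notin J}\frac{\Omega_i}{(x-\beta_i)^\sigma}\equiv0\pmod{\mm^{r+1}}.$$
The $\Omega_i$ do not involve $x$, and the functions $(x-\beta_i)^{-\sigma}$ are linearly independent over $K(x_J)$. Comparing the coefficients of each monomial of degree $r$ in the $\epsilon_i$, we conclude that every $\Omega_i$ vanishes modulo $\mm^{r+1}$.
\end{proof}

\section{Optimal $L$ list-decodable RS codes}\label{all}
\noindent In this section we prove the following theorem, from which the main result follows quickly.

\begin{theorem}\label{hitting}
For every nonsingular pattern of width at most $L$, its determinant $\Delta$ satisfies $\Delta(\alpha_1(t),\ldots,\alpha_n(t))\ne0$ in $\F_p[t]$.
\end{theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
The polynomials $\alpha_i(t)$ have degree less than $2E$, and they are distinct modulo $t^2$. The polynomial in Theorem \ref{hitting} has degree less than $2ELk^2\le\lambda^{\lambda^3+12}k^6$. Hence $\vec\alpha=(\alpha_i(\gamma))_i$ is an evaluation vector, and $M_{\ma B}(\vec\alpha)$ is invertible for every nonsingular pattern $\ma B$ of width at most $L$.

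Now let $\ma B$ be any pattern of width $m\le L$, and take a maximal independent set of rows of $M_{\ma B}(\vec x)$. The functionals $f\mapsto f_a(x_i)$, for $a\in[m]$ and $i\in[k]$, span the whole $mk$-dimensional dual space. Adding some of them completes the chosen rows to the matrix of a nonsingular pattern. The chosen rows thus remain independent at $\vec\alpha$. Since substitution cannot increase the rank, $\vec\alpha$ is $L$-equivalent to $\vec x$. The result follows from Theorem \ref{generic} and Lemma \ref{transfer}.
\end{proof}

To prove Theorem \ref{hitting}, we keep the notation of Section \ref{modules}. Let $\mu$ be the order of $\Delta$ at $\vec\beta$, and write
$$\Delta(\vec\beta+\vec\xi\,)=\sum_{j\ge\mu}\Delta_j(\vec\xi\,),$$
where $\Delta_j$ is a form of degree $j$ with coefficients in $\F_p[t]$.

\subsection{The order of vanishing}
\begin{lemma}\label{order}
We have $\mu<\lambda$.
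\end{lemma}

The proof relies on the next claim. For $j\in I$, let $V_j\subseteq K[x]$ be the $K$-span of the determinants $\det(B_jg_1,\ldots,B_jg_{c_j})$, where $g_1,\ldots,g_{c_j}\in\ma M$ have degree at most $k+m^4$.

\begin{claim}\label{one-variable}
Every nonzero $h\in V_j$ has order at most $2^{7m}$ at $\beta_j$.
\end{claim}

\begin{proof}
Put $c=c_j$ and $d=\min_ad_a$. In this proof $Y$, $Y_i$ and $Z_i$ are evaluated at $\vec x=\vec\beta$. Call $\eta\in\wedge^cK[x]^m$ \emph{admissible} if, for every $i$ and every $c$-subset $S\subseteq[m]$, the $S$-th entry of $(\wedge^cU_i)\eta$ is divisible by $(x-\beta_i)^{|S\cap[c_i]|}$. For such $\eta$, by \eqref{local}, the vector
$$(\wedge^cY)^{-1}\eta=(\wedge^cY_i)^{-1}(\wedge^cZ_i)^{-1}(\wedge^cU_i)\eta$$
has no pole at any $\beta_i$, and so it is a polynomial vector. By \eqref{infinity}, $(\wedge^cY)^{-1}$ has degree at most $-cd$. Hence every nonzero admissible vector has degree at least $cd$.

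A wedge product of $c$ members of $\ma M$ is admissible. By the Cauchy-Binet formula, $h$ is therefore an $\F_p$-combination of the entries of an admissible vector $\omega$ of degree at most $c(k+m^4)$. Let $W$ be the $K'$-span of the entries of $\omega$, and let $r=\dim W\le2^m$.

The $K'$-linear maps $\tau:W\to K^{<cd}[x]$ form a $K$-space of dimension $rcd$. For every $i$ and $1\le s\le c$, require that the coefficient of $(x-\beta_i)^{s-1}$ in the Taylor expansion at $\beta_i$ vanish on $\tau(W_{i,s})$. This amounts to $\dim W_{i,s}$ linear equations over $K$. Together, these equations imply that $(x-\beta_i)^s$ divides every member of $\tau(W_{i,s})$. As $U_i$ has entries in $\F_p$, applying such a $\tau$ to the entries of $\omega$ gives an admissible vector of degree less than $cd$. This vector is zero, so $\tau=0$. Counting equations, we get
$$\sum_i\sum_{s=1}^c\dim W_{i,s}\ge rcd\ge rc(k-m),$$
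where we used Lemma \ref{degrees}. In addition, $h$ is a nonzero member of $W_{j,s}$ for $c<s\le\ord_{\beta_j}h$. Since $rc(k+m^4)+\binom r2\le2^{7m}k\le N$, Lemma \ref{zeros} applies and gives
$$rc(k-m)+\ord_{\beta_j}h-c\le rc(k+m^4)+\binom r2.$$
Thus $\ord_{\beta_j}h\le m+2^mm(m^4+m)+4^m\le2^{7m}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{order}]
Let $J$ be given by Proposition \ref{support}. Since $\Delta|_J\ne0$, the equations $B_if(\beta_i)=0$, $i\notin J$, are independent on the vectors of degree less than $k$. Their solution space thus has a basis $f_1,\ldots,f_u$ with $u=\sum_{j\in J}c_j$. Extending it to a basis of $K^{<k}[x]^m$ makes the matrix block triangular. Hence $\Delta|_J$ is a nonzero scalar multiple of the $u\times u$ determinant $\det(B_jf_a(x_j))_{j\in J,a\in[u]}$.

Put $g_a=f_a\prod_{j\in J}(x-\beta_j)$. Then $g_a\in\ma M$ and $\deg g_a\le k+m^4$. The polynomial $\det(B_jg_a(x_j))_{j,a}$ is a nonzero multiple of $\Delta|_J$, so its order at $(\beta_j)_{j\in J}$ is at least $\mu$. By Laplace expansion it belongs to $\bigotimes_{j\in J}V_j$, where $V_j$ is written in the variable $x_j$. By Claim \ref{one-variable}, truncating the Taylor expansion at $\beta_j$ after degree $2^{7m}$ is injective on $V_j$. A tensor product of injective linear maps is injective, and therefore $\mu\le|J|\cdot2^{7m}\le m^42^{7m}<\lambda$.
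\end{proof}

\subsection{A fixed space of directions}
\noindent Lemma \ref{order} bounds the degree of $\Delta_\mu$, but this form may still have many variables. We next reduce their number.

\begin{lemma}\label{directions}
Let $z$ and $y_1,\ldots,y_{\lambda^3}$ be variables, and let
$$\xi_i=\sum_{b=1}^{\lambda^3}\frac{y_b}{z+b-\beta_i}.$$
Then $\Delta_\mu(\vec\xi\,)\ne0$.
\end{lemma}

\begin{proof}
We may assume that $\mu\ge1$. Let $z_1,\ldots,z_\mu$ be variables, and let $\nabla_l=\sum_i(z_l-x_i)^{-1}\partial_i$. The function $F=\Delta/\Delta^*$ has lowest term $\Delta_\mu/\Delta^*(\vec\beta)$ at $\vec\beta$. Its derivatives of order less than $\mu$ vanish there, so
\begin{equation}\label{theta}
\Theta(z_1,\ldots,z_\mu):=(\nabla_\mu\cdots\nabla_1F)(\vec\beta)=\sum_{i_1,\ldots,i_\mu}\frac{(\partial_{i_1}\cdots\partial_{i_\mu}F)(\vec\beta)}{(z_1-\beta_{i_1})\cdots(z_\mu-\beta_{i_\mu})}.
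\end{equation}
This function is symmetric. It is nonzero because $\mu<p$ and the $\beta_i$ are distinct. With $P(z)=\prod_{i\in I}(z-\beta_i)$, define the nonzero polynomial
$$\widetilde\Theta=\Theta\cdot\prod_{l}P(z_l)\cdot\prod_{j<l}(z_l-z_j)^\mu.$$

\begin{claim}\label{tensor}
There is a $K$-subspace $V\subseteq K^{<p}[z]$ with $\dim V\le\lambda^3$ such that $\widetilde\Theta\in V^{\otimes\mu}$.
\end{claim}

We postpone the proof of the claim. Choose a basis $u_1,\ldots,u_r$ of $V$ consisting of monic polynomials of distinct degrees $e_1,\ldots,e_r<p$. Replace the rows of the matrix $(u_j(z+b))_{b,j\in[r]}$ by their iterated differences. One sees that the coefficient of $z^{\sum_je_j-\binom r2}$ in its determinant is
$$\det\big(e_j(e_j-1)\cdots(e_j-s+1)\big)_{0\le s<r,\,j\in[r]}=\prod_{j<j'}(e_{j'}-e_j)\ne0.$$
Thus evaluation at $z+1,\ldots,z+r$ is injective on $V$ with scalars extended to $K(z)$, and so is its $\mu$-th tensor power. Hence there are $b_1,\ldots,b_\mu\in[r]$ such that $\widetilde\Theta$, and therefore $\Theta$, is nonzero at $(z+b_1,\ldots,z+b_\mu)$. By \eqref{theta} and the chain rule,
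$$\frac{\partial^\mu\Delta_\mu(\vec\xi\,)}{\partial y_{b_1}\cdots\partial y_{b_\mu}}=\Delta^*(\vec\beta)\,\Theta(z+b_1,\ldots,z+b_\mu)\ne0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Claim \ref{tensor}]
For $0\le l\le\mu$ and $e\ge0$, let $K_l=K(z_1,\ldots,z_l)$, and let $\ma Q_{l,e}$ be the following set of functions of a variable $y$:
$$y^s\quad(0\le s<\sigma),\qquad\qquad(z_j-y)^{-s}\quad(1\le j\le l,\ 1\le s\le e).$$
For a function $\rho$ put $A[\rho]=\sum_i\rho(x_i)A_i$. Let $\ma A_l$ be the $K_l$-algebra generated by the entries of $G_1,\ldots,G_\sigma$ and of the matrices $A[\rho]$, $\rho\in\ma Q_{l,l}$. We first show that for every $g\in\ma A_l$ there is a finite sum
\begin{equation}\label{gradient}
\partial_ig=\sum_\kappa g_\kappa\,\rho_\kappa(x_i)\,(A_i)_{a_\kappa b_\kappa}\qquad\text{for all }i,
\end{equation}
where $g_\kappa\in\ma A_l$, $\rho_\kappa\in\ma Q_{l,l+1}$ and $a_\kappa,b_\kappa\in[m]$ do not depend on $i$.

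By the product rule it suffices to check the generators. For $G_s$ this is \eqref{dG}. For the others, expand \eqref{dA} at $x=\infty$ and at $x=z_j$. Writing $\{X,X'\}=XX'-X'X$, we obtain
\begin{align*}
\partial_iA[y^s]&=sx_i^{s-1}A_i+\sum_{u=0}^{s-1}x_i^{u}\,\{A_i,A[y^{s-1-u}]\},\\
\partial_iA[(z_j-y)^{-s}]&=\frac{sA_i}{(z_j-x_i)^{s+1}}+\sum_{u=1}^{s}\frac{\{A_i,A[(z_j-y)^{u-s-1}]\}}{(z_j-x_i)^{u}}.
\end{align*}
Both have the form \eqref{gradient}.

By partial fractions, for $l<\mu$ and $\rho\in\ma Q_{l,l+1}$ the function $\rho(y)/(z_{l+1}-y)$ lies in the $K_{l+1}$-span of $\ma Q_{l+1,l+1}$. So \eqref{gradient} implies that $\nabla_{l+1}\ma A_l\subseteq\ma A_{l+1}$. By Lemma \ref{few-functions} we have $F\in\ma A_0$, and hence $\nabla_{\mu-1}\cdots\nabla_1F\in\ma A_{\mu-1}$.

Apply \eqref{gradient} once more, and from now on evaluate $A_i$ and $A(x)$ at $\vec x=\vec\beta$. We find that $\Theta$ is a $K_{\mu-1}$-combination of functions
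$$\sum_i\frac{\rho(\beta_i)(A_i)_{ab}}{z_\mu-\beta_i}=\rho(z_\mu)A(z_\mu)_{ab}-\sum_i\frac{\rho(z_\mu)-\rho(\beta_i)}{z_\mu-\beta_i}(A_i)_{ab},\qquad\rho\in\ma Q_{\mu-1,\mu}.$$
After multiplication by $\prod_{j<\mu}(z_\mu-z_j)^\mu$, both $\rho(z_\mu)$ and the difference quotients become polynomials in $z_\mu$ of degree less than $\mu^2+\sigma$. Let $V$ be the $K$-span of the polynomials
$$z^sP(z)\quad\text{and}\quad z^sP(z)A(z)_{ab},\qquad0\le s<\mu^2+\sigma,\quad a,b\in[m].$$
Then $\widetilde\Theta$, as a polynomial in $z_\mu$, lies in the $K_{\mu-1}$-span of $V$. Permuting the variables changes $\widetilde\Theta$ at most by a sign, so the same holds for every variable. Expanding $\widetilde\Theta$ in a basis of $K[z]$ that extends a basis of $V$ shows that $\widetilde\Theta\in V^{\otimes\mu}$. Finally, by Lemma \ref{order}, $\dim V\le(m^2+1)(\mu^2+\sigma)\le\lambda^3$, and the members of $V$ have degree less than $mk+\mu^2+\sigma\le\lambda^3k<p$.
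\end{proof}

\subsection{Proof of Theorem \ref{hitting}}
\noindent It remains to replace the auxiliary variables by powers of $t$.

\begin{proof}[\textbf{Proof of Theorem \ref{hitting}}]
With $\vec\xi$ as in Lemma \ref{directions},
$$\Gamma=\Delta_\mu(\vec\xi\,)\prod_{i\in I}\prod_{b=1}^{\lambda^3}(z+b-\beta_i)^\mu$$
is a nonzero polynomial over $\F_p$ in $t$, $z$ and the $y_b$. The product has fewer than $\lambda^4Lk$ linear factors in $z$, and the coefficients of $\Delta_\mu$ have degree less than $NLk^2$ in $t$. Therefore
$$\deg_t\Gamma<NLk^2+N\lambda^4Lk\le\lambda^6k^3,\qquad\deg_z\Gamma<\lambda^5k,\qquad\deg_{y_b}\Gamma<\lambda.$$
The substitution $z=t^{\lambda^6k^3}$, $y_b=t^{\lambda^{10+b}k^4}$ thus maps distinct monomials of $\Gamma$ to distinct powers of $t$, with exponents less than $E$.

After this substitution, each $z+b-\beta_i$ is a unit of $\F_p[[t]]$, since its constant term is $b\ne0$. Hence the $\xi_i$ become power series, and $\Delta_\mu(\vec\xi\,)\not\equiv0\pmod{t^E}$. By \eqref{points}, $\alpha_i(t)=\beta_i+t^E\eta_i$ with $\eta_i\equiv\xi_i\pmod{t^E}$. We conclude that
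$$\Delta(\alpha_1(t),\ldots,\alpha_n(t))=\sum_{j\ge\mu}t^{jE}\Delta_j(\vec\eta\,)\equiv t^{\mu E}\Delta_\mu(\vec\xi\,)\not\equiv0\pmod{t^{(\mu+1)E}}.\qedhere$$
\end{proof}

\section{Conclusions and open questions}\label{conclusion}
\noindent We have shown that for every fixed list size, RS codes that attain the generalized Singleton bound can be constructed in deterministic polynomial time. The following questions are not settled by our results.

\begin{enumerate}
\item Is there an explicit construction over a field of size $2^{O_L(n)}$, or $n^{O_L(k)}$ (see \cite{BDG})? The determinants have degree quadratic in $k$, so an argument that compares their degree with the degree of $\gamma$ cannot reach this size. On the other hand, Lemma \ref{transfer} uses only $2^{O(Ln)}$ patterns. By Theorem \ref{hitting} and the union bound, most elements $\gamma$ of a field of size $2^{O_L(n)}$ work in \eqref{points}, and it would suffice to find one.
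\item Can one construct in polynomial time a single RS code that is exactly optimal for all $L$? Theorem \ref{simple} loses about $L/2$ errors, and the constant in Theorem \ref{main} is doubly exponential in $L$.
\item Is the perturbation in \eqref{points} necessary, or are the points $\phi_N(i\gamma)$ already optimal when $N$ is a large multiple of $k$?
\item Our proofs use the large characteristic in several places. Is there a polynomial time construction in characteristic $2$?
\end{enumerate}

{\small
\begin{thebibliography}{99}
\bibitem{ASS} M. Agrawal, C. Saha and N. Saxena. Quasi-polynomial hitting-set for set-depth-$\Delta$ formulas. In \emph{STOC}, 2013.
\bibitem{AGG} O. Alrabiah, R. Goyal and V. Guruswami. Preprint on explicit Reed-Solomon codes achieving list-decoding capacity. ECCC, 2026. Cited as described in \cite{CGG,YZ} and arXiv:2612.40389.
\bibitem{AGL2} O. Alrabiah, V. Guruswami and R. Li. AG codes have no list-decoding friends: approaching the generalized Singleton bound requires exponential alphabets. In \emph{SODA}, 2024.
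\bibitem{AGL1} O. Alrabiah, V. Guruswami and R. Li. Randomly punctured Reed-Solomon codes achieve list-decoding capacity over linear-sized fields. In \emph{STOC}, 2024.
\bibitem{BCPZZ} J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang and K. Z. Zheng. Algorithmic list decoding of Reed-Solomon codes up to capacity. arXiv:2609.08005, 2026.
\bibitem{BDG} J. Brakensiek, M. Dhar and S. Gopi. Improved field size bounds for higher order MDS codes. \emph{IEEE Trans. Inform. Theory}, 2024. arXiv:2212.11262.
\bibitem{BGM0} J. Brakensiek, S. Gopi and V. Makam. Lower bounds for maximally recoverable tensor codes and higher order MDS codes. \emph{IEEE Trans. Inform. Theory}, 2022. arXiv:2107.10822.
\bibitem{BGM} J. Brakensiek, S. Gopi and V. Makam. Generic Reed-Solomon codes achieve list-decoding capacity. In \emph{STOC}, 2023. arXiv:2206.05256.
\bibitem{CGG} A. Chatterjee, S. Ghosh, Z. Guo, R. Gurjar, R. Raj and Z. Zhang. Deterministic constructions of Reed-Solomon codes beyond the Johnson bound. arXiv:2610.31922, 2026.
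\bibitem{CZ} Y. Chen and Z. Zhang. Explicit folded Reed-Solomon and multiplicity codes achieve relaxed generalized Singleton bounds. In \emph{STOC}, 2025.
\bibitem{GZ} Z. Guo and Z. Zhang. Randomly punctured Reed-Solomon codes achieve the list decoding capacity over polynomial-size alphabets. In \emph{FOCS}, 2023.
\bibitem{GK} V. Guruswami and S. Kopparty. Explicit subspace designs. \emph{Combinatorica}, 36, 2016.
\bibitem{Jeronimo} F. G. Jeronimo. Algorithmic list decoding at capacity and optimal proximity gaps for Reed-Solomon codes. arXiv:2609.05870, 2026.
\bibitem{Kaplansky} I. Kaplansky. \emph{An Introduction to Differential Algebra}. Hermann, 1957.
\bibitem{Lovett} S. Lovett. MDS matrices over small fields: a proof of the GM-MDS conjecture. In \emph{FOCS}, 2018.
\bibitem{Roth} R. M. Roth. Higher-order MDS codes. \emph{IEEE Trans. Inform. Theory}, 2022.
\bibitem{Schlesinger} L. Schlesinger. \"Uber eine Klasse von Differentialsystemen beliebiger Ordnung mit festen kritischen Punkten. \emph{J. Reine Angew. Math.}, 141, 1912.
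\bibitem{ST} C. Shangguan and I. Tamo. Combinatorial list-decoding of Reed-Solomon codes beyond the Johnson radius. In \emph{STOC}, 2020.
\bibitem{Shoup} V. Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Math. Comp.}, 54, 1990.
\bibitem{YH} H. Yildiz and B. Hassibi. Optimum linear codes with support-constrained generator matrices over small fields. \emph{IEEE Trans. Inform. Theory}, 2019.
\bibitem{YZ} C. Yuan and R. Zhu. Explicit Reed-Solomon codes over prime fields of linear size for list decoding up to capacity. arXiv:2612.20746, 2026.
\end{thebibliography}
}
\end{document}
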